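\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}\def\A{{\mathbb A}}\def\P{{\mathbb P}}
\def\Gm{{\mathbb G}_m}
\def\cF{{\mathscr F}}\def\cG{{\mathscr G}}\def\cH{{\mathscr H}}
\def\cK{{\mathscr K}}\def\cL{{\mathscr L}}\def\cO{{\mathscr O}}
\def\cP{{\mathscr P}}\def\cY{{\mathscr Y}}
\def\Hom{{\mathrm{Hom}}}\def\Ev{{\mathrm{Ev}}}\def\GL{{\mathrm{GL}}}
\def\Sp{{\mathrm{Sp}}}\def\Spec{{\mathrm{Spec}\,}}
\def\ot{\otimes}\def\ol{\overline}\def\lra{\longrightarrow}

\begin{document}
\title{Siegel's Problem for Hypergeometric Motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
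For every $d\ge6$, a positive proportion of the hypersurfaces of degree $d$ in $\P^4$ over $\Q$ have a motive outside the Tannakian category generated by all hypergeometric motives and all abelian varieties over $\ol\Q$. Under the period conjecture, their periods are transcendental over the field generated by the values of the series ${}_nF_{n-1}$ with rational parameters at algebraic points. The proof rests on a restriction on the local monodromy of hypergeometric motives which holds at wild primes as well as at tame ones.
\end{abstract}

\maketitle

\section{Introduction}

Siegel \cite{siegel} asked whether every $E$-function is a polynomial in hypergeometric $E$-functions. Fischler and Rivoal \cite{FR} formulated the same problem for $G$-functions, using algebraic pull-backs of the series ${}_nF_{n-1}$ with rational parameters. The answer is negative in both cases, by Fres\'an--Jossen \cite{FJ} and Fres\'an--Lam--Qin \cite{FLQ} respectively. In this paper we consider the second problem for numbers instead of functions. Is every period algebraic over the field generated by the values of these series at algebraic points? Such values are expressed by periods of hypergeometric motives (see \cite{RRV} for a survey), so the underlying geometric question is whether hypergeometric motives generate the Tannakian category of motives over $\ol\Q$.

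The results on functions do not decide this. The proof in \cite{FLQ} uses the monodromy groups of hypergeometric equations, which are known by Beukers--Heckman \cite{BH}. At an algebraic point, however, a hypergeometric motive may decompose or acquire a smaller Galois group, and there is no classification of such points. Since the rank, the parameters and the point are all arbitrary, one has to rule out an accidental occurrence of a given motive in any of countably many fibers. As far as we know, no pure motive over $\ol\Q$ has been excluded before.

Our first result is local. Let $N$ be the monodromy operator, at a finite place, of an irreducible constituent of a hypergeometric Galois representation. We prove that every eigenvalue of Frobenius on the image of $N^2$ has a power in a cyclotomic field. At a prime which does not divide the denominators of the parameters, this follows from Katz's theory \cite{katz} of hypergeometric sheaves. The point is that it holds at the wild primes too. This is indispensable for us, because a given motive has only finitely many bad primes and the denominators may be divisible by all of them.

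Our second result answers the geometric question in the negative. We exhibit smooth hypersurfaces in $\P^4$ over $\Q$ whose Galois representations are independent of those of all hypergeometric motives and all abelian varieties taken together. Both results are unconditional. The consequence for numbers is deduced under Grothendieck's period conjecture. General theorems on relations among periods have recently been announced in \cite{openai}; we do not use them.

The statements are collected in \S\ref{main-sect} (Theorems \ref{local}, \ref{global} and Corollary \ref{periods}). The idea of excluding a motive from a Tannakian category through a simple factor of its Lie algebra goes back to Deligne \cite{K3} and Schoen \cite{schoen}, who treated the category generated by abelian varieties, and it is also used in \cite{FJ}, \cite{FLQ}. For the local theorem we use that hypergeometric sheaves are {\it invertible for convolution} \cite{katz}, \cite{GL}. We transfer this property to nearby cycles on $p$-adic discs, where it bounds the rank of a {\it Fourier transform}. The wildly ramified part is reached by twisting with analytic character sheaves of the kind introduced by Ramero \cite{ramero}.

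\medskip

\noindent{\bf Notations.}
We fix a prime $\ell$ and put $\Lambda=\ol\Q_\ell$. Sheaves and representations have coefficients in $\Lambda$, and cohomology is taken over an algebraic closure. We write $G_k$ for the absolute Galois group of $k$, and $\mathbb D$ for Verdier duality. For $a\in\Q/\Z$, $\cK_a$ is the Kummer sheaf $x^a$ on $\Gm$. In characteristic $p$, $\cL(f)$ is the Artin--Schreier sheaf of a function $f$. A constituent is a simple subquotient. The {\it drop} of a sheaf on a curve at a point is the codimension of the inertia invariants in its generic stalk.

\section{Galois Representations and Cyclotomic Numbers}

\subsection{Monodromy operators}
Let $K$ be a finite extension of $\Q_p$ with $p\ne\ell$. Let $I_K$ be its inertia group and $t_\ell\colon I_K\to\Z_\ell$ the tame character. An element of $G_K$ is a {\it Frobenius element} if its image in $G_K/I_K=\hat\Z$, called its degree, is a non-zero integer. On any representation, an open subgroup of $I_K$ acts by $g\mapsto\exp(t_\ell(g)N)$ with $N$ nilpotent, and conjugation by $G_K$ multiplies $N$ by the cyclotomic character.

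We say that $\lambda\in\Lambda^\times$ is {\it cyclotomic} if a positive power of $\lambda$ lies in $\Q(\mu_\infty)$. This depends only on the class of $\lambda$ in $\Lambda^\times\ot\Q$, and the cyclotomic classes form a subspace.

\subsection{Frobenius classes}\label{ev-sect}
Let $\Delta\to G_K$ be a homomorphism of profinite groups with open image, and $\Delta^0$ the inverse image of $I_K$. Let $W$ be a representation of $\Delta$ such that $\Delta^0$ acts on the semisimplification $W^{ss}$ through a finite group. For $g\in\Delta$ mapping to a Frobenius element, put
\[
\Ev(\Delta,W):=\{\lambda\ot(\deg g)^{-1}\mid \lambda\text{ is an eigenvalue of $g$ on }W\}\subset\Lambda^\times\ot\Q.
\]
This is independent of $g$, because two such elements have non-zero powers of equal degree which agree on $W^{ss}$. In particular, it does not change when $\Delta$ is replaced by a closed subgroup with open image in $G_K$.

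\subsection{Admissible representations}
Let $k$ be a number field. Consider the following condition on a representation $U$ of $G_k$.
\begin{enumerate}
\item[$(*)$] At each finite place not above $\ell$, the ratio of any two eigenvalues of a Frobenius element on $N^2U$ is cyclotomic.
\end{enumerate}
It passes to subquotients, duals and twists by characters. We call $U$ {\it admissible} if, after a finite extension of $k$, it has a filtration whose graded pieces satisfy $(*)$. Extensions of admissible representations are admissible. Representations of dimension at most $3$ are admissible, and so is $H^1$ of an abelian variety, on which $N^2=0$.

\section{Hypergeometric Varieties and Sheaves}

\subsection{Setting and notation}
For $n,m\ge1$ and $t\in\ol\Q^\times$, let $X(n,m,t)$ be the smooth affine variety
\[
u_i^m+v_i^m=1,\quad u_iv_i\ne0\quad(1\le i\le n),\qquad (u_1\cdots u_n)^m=t.
\]
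A {\it hypergeometric motive} is a subquotient of the cohomology of some $X(n,m,t)$. We impose no condition of non-resonance, and $t=1$ is allowed.

We recall some standard facts on a perverse sheaf $P$ on $\Gm$ over an algebraically closed field of characteristic $\ne\ell$ (\cite{katz} Ch.~8, \cite{GL}). One has $H^i_c(\Gm,P)=0$ for $i\ne0,1$, and $H^1_c\neq0$ if and only if $P$ has a constant quotient. For all but finitely many Kummer sheaves $\cK$, the map $H^*_c(P\ot\cK)\to H^*(P\ot\cK)$ is bijective and both sides are concentrated in degree $0$. By the Grothendieck--Ogg--Shafarevich formula, the Euler characteristic $\chi(P)$ is at least the sum of the drops at the points of $\Gm$, and a simple $P$ with $\chi(P)=0$ is lisse and tame of rank one. If $P$ is defined over a number field or a $p$-adic field, such constituents are Kummer sheaves by the local monodromy theorem.

Let $K$ be as in \S 2.1. We call a perverse sheaf $\cF$ on $\mathbb G_{m,K}$ {\it hypergeometric} if the following hold.
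\begin{enumerate}
\item[\bf(a)] $\cF$ is geometrically simple and is not supported at a point.
\item[\bf(b)] $\chi(\cF)=1$.
\item[\bf(c)] For every $a\in\Q/\Z$, the eigenvalues of Frobenius elements on the line $H^0_c(\Gm,\cF\ot\cK_a)$ are cyclotomic.
\end{enumerate}
In {\bf(c)}, $K$ is enlarged so that $\cK_a$ is defined. These conditions are stable under twists by Kummer sheaves. By {\bf(a)} and {\bf(b)}, $\cF=j_*V[1]$ for a lisse sheaf $V$ on $S=\Gm\setminus\{t_0\}$, where $t_0\in K^\times$ is the unique singular point. We also write $V$ for the representation of $\pi_1(S)$, and $\cF_t$ for the stalk of $j_*V$ at $t$.

\subsection{Reduction to hypergeometric sheaves}
\begin{prop}\label{reduction}
Over a sufficiently large number field, $H^i_c(X(n,m,t),\Lambda)$ has a filtration in which every graded piece either has dimension one, or is a subquotient of $\cF_t$ for a sheaf $\cF$ that is hypergeometric at each finite place not above $\ell$.
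\end{prop}
\begin{proof}
Decompose under $\mu_m^{2n}$. Up to a shift, each summand is the cohomology of the stalk at $t$ of a multiplicative convolution $\cH=\cH_1*_!\cdots*_!\cH_n$. Here $\cH_i$ is the rank one sheaf $x^{a_i}(1-x)^{b_i}$ on $\Gm\setminus\{1\}$, extended by zero and placed in degree $-1$. We have
\begin{equation}\label{kunneth}
R\Gamma_c(\cH\ot\cK_a)=\bigotimes_iR\Gamma_c(\cH_i\ot\cK_a).
\end{equation}
The factors are summands of the cohomology of open Fermat curves. Their constituents have dimension one, with cyclotomic Frobenius eigenvalues. Indeed, the characters of $\mu_r^2$ occur at most once in $H^1$ of the Fermat curve of degree $r$. So its Jacobian has potentially good reduction, and the Frobenius endomorphism of a reduction lies in the image of $\Q[\mu_r^2]$.

If $b_i=0$, then $\cH_i$ is an extension of $\cK_{a_i}[1]$ by the unit object $\delta_1$. Since $\cK_a*_!A=\cK_a\ot R\Gamma_c(A\ot\cK_{-a})$, induction on $n$ allows us to assume that all $b_i\ne0$. Then \eqref{kunneth} is a line in degree $0$ for every $a$. For $j\ne0$ the sheaf ${}^pH^j(\cH)$ therefore has Euler characteristic $0$ and no Kummer quotient, so it vanishes. Thus $\cH$ is perverse, has no Kummer quotient, and $\chi(\cH)=1$.

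Let $\cG\subset\cH$ be the largest subobject with $\chi=0$. The quotient $\cF$ has $\chi=1$ and has no Kummer subobject or quotient, hence is geometrically simple. There is an exact sequence
\[
0\to H^0_c(\cG\ot\cK_a)\to H^0_c(\cH\ot\cK_a)\to H^0_c(\cF\ot\cK_a)\to H^1_c(\cG\ot\cK_a)\to0.
\]
The dimension of the first term is the number of unipotent Jordan blocks of the lisse sheaf $\cG\ot\cK_a$. So there is at most one block for each $a$, and the stalks of $\cG$ have constituents of dimension one. If there is no block, the middle map is bijective. If there is one, the other two maps are bijective and the last term is a Tate twist of the first. In both cases {\bf(c)} follows. Finally, if $\cF$ is supported at a point, its stalk has dimension one.
\end{proof}

\subsection{Two properties of hypergeometric sheaves}
Let $\cF=j_*V[1]$ be hypergeometric over $K$.

\begin{lem}\label{ends}
Let $\Delta\subset\pi_1(S)$ be a decomposition group at $0$ or $\infty$. Then $\Ev(\Delta,V)$ is defined and consists of cyclotomic classes.
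\end{lem}
\begin{proof}
The geometric local monodromy $T$ is quasi-unipotent. After enlarging $K$, each constituent of $V$ is therefore a subquotient of some $(V\ot\cK_a)^T$, up to a Tate twist and a character of finite order. Since $V\ot\cK_a$ has no global section, $(V\ot\cK_a)^T$ injects into $H^0_c(\cF\ot\cK_a)$. Now apply {\bf(c)}.
\end{proof}

On $\Gm\times\Gm$ with coordinates $(y,x)$, put
\begin{equation}\label{AB}
A:=\cF(yx)\ot(\mathbb D\cF)(x),\qquad B:=R\mathrm{pr}_{1!}A.
\end{equation}

\begin{lem}\label{invertible}
Among the geometric constituents of the sheaves ${}^pH^j(B)$, the skyscraper $\delta_1$ occurs once, and all the others are Kummer sheaves.
\end{lem}
\begin{proof}
By the K\"unneth formula $R\Gamma_c(B\ot\cK_a)$ is a line, so $\sum_j\chi({}^pH^jB)=1$. The stalk $H^j(B)_y$ is dual to $\Hom(\cF(yx),\cF(x)[-j])$. It vanishes for $j>0$. For $j=0$ it is non-zero exactly when $y=1$, since $\cF$ has just one singular point. Hence $B\in{}^pD^{\le0}$ and $\delta_1$ is a quotient of ${}^pH^0(B)$.
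\end{proof}

\section{Main Theorems}\label{main-sect}

\subsection{Monodromy theorem}
\begin{thm}[Monodromy theorem]\label{local}
Let $\cF$ be a hypergeometric sheaf over a finite extension $K$ of $\Q_p$, $p\ne\ell$, and let $t\in K^\times$. Then the eigenvalues of Frobenius elements on $N^2\cF_t$ are cyclotomic. Consequently, the $\ell$-adic realization of every hypergeometric motive is admissible.
\end{thm}
The second assertion follows from the first by Proposition \ref{reduction} and Poincar\'e duality.

\subsection{Independence theorem}
We order hypersurfaces over $\Q$ by the largest coefficient of an integral equation. One prime $\ell$ suffices for our purpose, and we take $\ell=5$.

\begin{thm}[Independence theorem]\label{global}
Let $d\ge6$. A positive proportion of the smooth hypersurfaces $T\subset\P^4_\Q$ of degree $d$ have the following property. Put $M=H^3(T,\Lambda)$. For every number field $k$ and every admissible representation $U$ of $G_k$, the Zariski closure of the image of $G_k$ in $\GL(M)\times\GL(U)$ contains $\Sp(M)\times\{1\}$.

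In particular, the motive $H^3(T)$ does not belong to the Tannakian category generated by the hypergeometric motives and the abelian varieties over $\ol\Q$.
\end{thm}
Here one may take Nori motives \cite{HMS}. The last assertion follows from the first because an object of that category is a subquotient of a tensor construction on finitely many generators, whose direct sum $U$ can be taken admissible.

\subsection{Interpretation in terms of periods}
Let $\mathbf H\subset\mathbb C$ be the field generated over $\ol\Q$ by the following numbers.
\begin{enumerate}
\item The values of the principal branches of ${}_nF_{n-1}(a_1,\dots,a_n;b_1,\dots,b_{n-1};t)$, for all $n$, all rational parameters and all algebraic $t\notin(1,\infty)$. For $t=1$ we assume $\sum b_j>\sum a_i$.
\item The values of $\Gamma$ at positive rational numbers.
\item The integrals of algebraic differentials on curves over $\ol\Q$, along closed paths or paths with algebraic end points.
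\end{enumerate}
By the {\it period conjecture} we mean that the transcendence degree of the field of periods of any Nori motive over $\ol\Q$ is the dimension of its motivic Galois group (\cite{HMS} Ch.~13).

\begin{cor}\label{periods}
Assume the period conjecture. Let $T$ be as in Theorem \ref{global} and put $b=\dim H^3(T)$. Then the periods of $H^3(T)$ generate a field of transcendence degree $b(b+1)/2$ over $\mathbf H$. For all non-zero $\gamma\in H_3(T(\mathbb C),\Q)$ and $\omega\in H^3_{\mathrm{dR}}(T/\ol\Q)$, the number $\int_\gamma\omega$ is transcendental over $\mathbf H$.
\end{cor}

\begin{rem}
Abelian varieties are admissible, so our method cannot decide whether they lie in the category generated by hypergeometric motives alone. We do not treat confluent series.
\end{rem}

\section{Key Lemmas}\label{key-sect}

This section is geometric. We fix a spherically complete, algebraically closed extension $\Omega$ of $\ol K$ with value group $\mathbb R_{>0}$ and residue field $\kappa=\ol{\mathbb F}_p$ (\cite{poonen}). Let $\cO$ be its valuation ring. We regard a hypergeometric sheaf $\cF=j_*V[1]$ as a sheaf over $\Omega$.

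\subsection{Nearby cycles and character sheaves}\label{near-sect}
We use the following properties of the nearby cycle functor $\Psi$ for schemes of finite presentation over $\cO$. It preserves constructibility and perversity, and commutes with duality, external products, smooth pull-back and proper push-forward (\cite{HS} \S\S4, 6). Moreover, $\Psi(A)$ depends only on the restriction of $A$ to the analytic tube of the special fiber, functorially in that restriction, and it computes the cohomology of the tube (\cite{berkovich} \S\S4, 5, applied modulo powers of $\ell$).

For $t\in\Omega^\times$ and $0<r\le1$, let $D(t,r)$ be the open disc $|x/t-1|<r$, and $\xi=\xi(t,r)$ its boundary point in the Berkovich line. If $r<1$, the closed disc $\ol D(t,r)$ has the coordinate $u=(x/t-1)/\varpi$ with $|\varpi|=r$, and its reduction is $\A^1_\kappa$. If $r=1$, we say that $\xi$ is on the {\it spine}; then the circle $|x|=|t|$ has reduction $\mathbb G_{m,\kappa}$. We write $\Psi_\xi$ for the nearby cycles on $\A^1_\kappa$ or $\mathbb G_{m,\kappa}$ respectively.

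Let $G_\xi\supset I_\xi$ be the decomposition and inertia groups of $\xi$ in the absolute Galois group of $\Omega(x)$. The group $I_\xi$ is pro-$p$, so it acts on $V$ through a finite quotient. The generic stalk of $\Psi_\xi\cF$ is $V^{I_\xi}$. In a finite Galois cover, the inertia group of a point above $\xi$ fixes every tangent direction at that point. Hence, for a sheaf which is lisse on $D(t,r)$ and near $\xi$,
\begin{equation}\label{inertia}
\text{the image of $I_\xi$ lies in the monodromy group on $D(t,r)$.}
\end{equation}

For a perverse sheaf $P$ on $\A^1_\kappa$, let $e(P)$ be the generic rank of its Fourier transform \cite{laumon}. For all but finitely many $\beta\in\kappa$, the map $H^*_c(P\ot\cL(\beta u))\to H^*(P\ot\cL(\beta u))$ is bijective, and both sides have dimension $e(P)$ and lie in degree $0$. The function $e$ is additive and invariant under duality. By the Grothendieck--Ogg--Shafarevich formula it is at least the drop at any point of $\A^1$. A simple $P$ with $e(P)=0$ is of the form $\cL(\beta u)[1]$.

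Next we define a sheaf $L_c$, to be thought of as $x^c$, for $c\in\Omega$. Choose $\pi$ with $\pi^{p-1}=-p$, and for $r<1$ put
\[
\varepsilon(r):=|\pi|\Big/\sup_{\ol D(t,r)}|\log(x/t)|.
\]
This decreases with $r$. For $\nu$ large, $f=\exp(p^\nu c\log(x/t))$ converges on $\ol D(t,r)$. Let $L_c$ be the rank one sheaf given by the torsor $w^{p^\nu}=f$ and a fixed embedding $\mu_{p^\infty}(\Omega)\to\Lambda^\times$. It does not depend on $\nu$, so it is defined on all of $D(t,1)$. On each $\ol D(t,r)$ it is the restriction of an algebraic sheaf, since $f$ may be replaced by a sufficiently close polynomial. By construction
\begin{equation}\label{character}
L_{c+c'}=L_c\ot L_{c'},\qquad L_c(yx)\cong L_c(y)\ot L_c(x)\quad(y\in D(1,1)).
\end{equation}

\begin{lem}\label{Lc}
\begin{enumerate}
\item[(i)] If $r<1$ and $|c|\le\varepsilon(r)$, then $L_c$ is trivial on $D(t,r)$, and on $\ol D(t,r)$ it is the lift of a sheaf $\cL(\beta u)$. Every $\beta\in\kappa$ arises in this way.
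\item[(ii)] The restrictions of Kummer sheaves to $D(t,1)$ are exactly the sheaves $L_c$ which have finite order on $D(t,1)$.
\item[(iii)] If $r<1$, then $e(\Psi_\xi(L_c[1]))=0$ for every $c$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The series $\exp(c\log(x/t))$ converges on $D(t,r)$, which gives triviality. The function $z=c\log(x/t)/\pi$ has norm at most $1$ on $\ol D(t,r)$. With $w=1+\pi w'$, the torsor $w^p=\exp(p\pi z)$ reduces to $w'-w'^p=\ol z$. As $\log$ is a homomorphism, $\ol z=\gamma\sum_ia_iu^{p^i}$, where the additive polynomial is fixed and non-zero and $\gamma$ runs through $\kappa$ as $c$ varies. Then $\cL(\ol z)\cong\cL(\beta u)$ with $\beta=\sum_i(\gamma a_i)^{1/p^i}$, and $\gamma\mapsto\beta$ is surjective.

(ii) Kummer sheaves of order prime to $p$ are trivial on $D(t,1)$, and those of $p$-power order give the $L_c$ with $c\in\Q_p$. If $L_{p^\nu c}$ is trivial on $D(t,1)$, then the binomial series $(1+s)^{p^\nu c}$ converges and has no zero on $|s|<1$. It therefore has coefficients in $\cO$ and defines an endomorphism of the formal multiplicative group. So $p^\nu c\in\Z_p$.

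(iii) Put $R=\Psi_\xi(L_c[1])$. By \eqref{character}, $R\boxtimes R$ is a pull-back under the addition map $\A^2\to\A^1$. Its twist by $\cL(\beta_1u_1+\beta_2u_2)$ has no compactly supported cohomology if $\beta_1\ne\beta_2$. Hence $e(R)^2=0$.
\end{proof}

\subsection{Key Lemma 1}
\begin{lem}[Key Lemma 1]\label{key1}
For distinct points $\xi_1,\dots,\xi_s$ on the spine, $\sum_i\chi(\Psi_{\xi_i}\cF)\le1$.
\end{lem}
\begin{proof}
Take the model of $\P^1$ whose special fiber is a chain of lines corresponding to the $\xi_i$. It contains the disjoint union $Z$ of $s$ copies of $\mathbb G_{m,\kappa}$ as an open subset. Let $\cK$ be a general Kummer sheaf of order prime to $p$, and let $P$ be the nearby cycles of the extension by zero of $\cF\ot\cK$. Then $H^0_c(Z,P)\to H^0(Z,P)$ is an isomorphism of spaces of dimension $\sum_i\chi(\Psi_{\xi_i}\cF)$. It factors through the cohomology of the whole special fiber, which is the line $H^0_c(\Gm,\cF\ot\cK)$.
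\end{proof}

\subsection{Key Lemma 2}
\begin{lem}[Key Lemma 2]\label{key2}
Let $\xi=\xi(t,r)$ with $r<1$. Then $e(\Psi_\xi(\cF\ot L_c))\le1$ for every $c\in\Omega$.
\end{lem}
\begin{proof}
Put $P=\Psi_\xi(\cF\ot L_c)$, and let $A$, $B$ be as in \eqref{AB}. Write $x=t(1+\varpi u)$ and $y=1+\varpi z$. We use the model
\[
\Spec\cO[z,(1+\varpi z)^{-1}]\times\P^1_u
\]
of $\Gm\times\P^1$. Let $Q$ be the nearby cycles of $A\ot L_c(y)$, extended by zero. It is a complex on $\A^1_\kappa\times\P^1_\kappa$.

The coordinate of $yx$ is $u+z+\varpi uz$, and $L_c(y)\cong L_c(yx)\ot L_{-c}(x)$ on the closed bidisc. Compatibility with external products and duality gives
\[
Q|_{\A^1\times\A^1}\cong P(u+z)\ot(\mathbb DP)(u).
\]
For general $\beta$, the K\"unneth formula now shows that
\[
H^0_c(\A^2,Q\ot\cL(\beta z))\lra H^0(\A^2,Q\ot\cL(\beta z))
\]
is an isomorphism of spaces of dimension $e(P)^2$. It factors through
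\[
H^0_c(\A^1\times\P^1,Q\ot\cL(\beta z))=H^0_c\bigl(\A^1,\Psi_{\xi(1,r)}(B\ot L_c)\ot\cL(\beta z)\bigr).
\]
We bound the last space by using the constituents in Lemma \ref{invertible}. The skyscraper contributes one dimension. The Kummer sheaves contribute nothing, by Lemma \ref{Lc} (ii) and (iii). Thus $e(P)^2\le1$.
\end{proof}

\subsection{Key Lemma 3}
We say that a character of $G_\xi$ is {\it elementary} if it is given by some $L_c$ when $r<1$, and by a rank one local system on $\Gm$ when $r=1$.

\begin{lem}[Key Lemma 3]\label{key3}
Let $\xi=\xi(t,r)$ with $0<r\le1$.
\begin{enumerate}
\item[(i)] An irreducible representation of $I_\xi$ occurring at least twice in $V$ is the restriction of an elementary character of finite order.
\item[(ii)] An irreducible representation of $G_\xi$ occurring at least twice in a composition series of $V$ is an elementary character.
\end{enumerate}
\end{lem}
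\begin{proof}
(i) Take a finite Galois cover of $S$ on which $V$ has pro-$\ell$ monodromy, and an equivariant semistable model of it having components above $\xi$. A general closed point of such a component is smooth and its stabilizer is the inertia group. Its formal fiber is an open disc, which has no non-trivial Galois cover of $\ell$-power degree. So, after changing $t$ without changing $\xi$, the sheaf $V$ is lisse on $D=D(t,r)$ and its monodromy group there is the image of $I_\xi$. The given representation corresponds to an irreducible sheaf $W$ on $D$, with finite monodromy, such that $W^{\oplus2}$ is a direct summand of $V|_D$. By \eqref{inertia} and Lemma \ref{Lc} (ii), it suffices to show that $W\cong L_c$ on $D$ for some $c$.

Consider the pairs $(s,c)$ with $0<s\le r$ and $\Hom(L_c,W)\ne0$ on $D(t,s)$. They exist, since $W$ is trivial near $t$. Order them by
\[
(s,c)<(s',c')\quad\Longleftrightarrow\quad s<s'\ \text{ and }\ |c-c'|\le\varepsilon(s).
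\]
Let $(s_i,c_i)$ be a chain with no largest element. By spherical completeness there is $c$ with $|c-c_i|\le\varepsilon(s_i)$ for all $i$. Then $L_c\cong L_{c_i}$ on $D(t,s_i)$. The spaces $\Hom(L_c,W)$ on these discs form a decreasing family of non-zero subspaces of the stalk at $t$, so their intersection is non-zero. Hence $(\sup s_i,c)$ is an upper bound. By Zorn's lemma there is a maximal pair $(s,c)$.

Suppose that $s<r$, so that $\ol D(t,s)\subset D$. Put $R=\Psi_{\xi(t,s)}(W\ot L_{-c}[1])$. Its generic stalk is non-zero by \eqref{inertia}. Since $R^{\oplus2}$ is a direct summand of $\Psi_{\xi(t,s)}(\cF\ot L_{-c})$, the complex $R$ is perverse and Lemma \ref{key2} gives $e(R)=0$. So $R$ contains some $\cL(\beta u)[1]$. By Lemma \ref{Lc} (i) there is $c'$ with $|c'-c|\le\varepsilon(s)$ such that the nearby cycles of $W\ot L_{-c'}$ have a non-zero global section. This means that $\Hom(L_{c'},W)\ne0$ on $\ol D(t,s)$. A section of a finite \'etale cover over a closed disc extends to a slightly larger open disc, and we contradict maximality. Thus $s=r$, and $W\cong L_c$ by irreducibility.

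(ii) Let $\sigma$ be such a representation. By (i) there is an elementary character $L$ of finite order such that $\sigma\ot L^{-1}$ has $I_\xi$-invariants. As $I_\xi$ is normal, it acts trivially on $\sigma\ot L^{-1}$. The middle extension of $\sigma\ot L^{-1}$ then occurs twice in $\Psi_\xi(\cF\ot L^{-1})$. If $r<1$, it has $e=0$ by Lemma \ref{key2}, and we conclude by Lemma \ref{Lc} (i). If $r=1$, it has $\chi=0$ by Lemma \ref{key1}. It is then a tame rank one local system on $\mathbb G_{m,\kappa}$, which lifts to $\mathbb G_{m,\Omega}$.
\end{proof}

\section{Proof of the Monodromy Theorem}

Let $\cF$ and $t$ be as in Theorem \ref{local}. We may enlarge $K$ freely.

\subsection{A semistable model}\label{model-sect}
Choose a finite \'etale Galois cover $Y\to S$, with group $G$, over which a lattice in $V$ is trivial modulo $\ell^2$. After enlarging $K$, we may assume that $Y$ is geometrically connected and that its compactification has a regular, strictly semistable, $G$-equivariant model $\cY$. We may also assume that $G$ exchanges the branches at no node, and that the points above $\{0,\infty,t_0,t\}$ are rational and specialize to distinct smooth points. Then $\cP=\cY/G$ is a semistable model of $\P^1$ (\cite{raynaud}, Appendice). Its special fiber is a tree of lines, which we identify with points of the Berkovich line.

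Let $\Pi$ be the image of $\pi_1(S)$ in $\GL(V)\times G_K$, and let $\widetilde\cP$ be the normalization of $\cP$ in the corresponding extension. Along a chain of components $\xi$ and closed points $y$ of the special fiber, we choose lifts to $\widetilde\cP$ which respect incidences. Let $D_\xi\supset J_\xi$ and $D_y\supset J_y$ be the decomposition and inertia groups in $\Pi$, and let $\Gamma_y$ be the kernel of $J_y\to G_K$.

Up to an extension of constants, $\widetilde\cP$ is a pro-$\ell$ cover of $\cY$. By Abhyankar's lemma it is obtained locally by extracting $\ell$-power roots of the equations of the components and of the marked sections. This gives the following facts, where $y$ lies on $\xi$.
\begin{enumerate}
\item[(1)] There is only one branch above $\xi$ at the lift of $y$. Hence $J_\xi\subset J_y\subset D_y\subset D_\xi$. An open subgroup of $J_y$ acts unipotently on $V$.
\item[(2)] The image of $J_\xi$ in $I_K$ is open, and an open subgroup of $J_\xi$ acts by $\exp(t_\ell(g)N_\xi)$ with $N_\xi$ nilpotent. Conjugation by $D_\xi$ multiplies $N_\xi$ by the cyclotomic character.
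\item[(3)] If $y$ is the node between $\xi$ and $\xi'$, then $N_\xi$ and $N_{\xi'}$ commute, and an open subgroup of $\Gamma_y$ has image $\exp(\Z_\ell(N_\xi-N_{\xi'}))$.
\item[(4)] If $y$ is the specialization of $t$, then $D_y$ contains a decomposition group of $t$, and the monodromy operator of $\cF_t\subset V$ is the restriction of $N_\xi$.
\end{enumerate}
For (3), note that a node of $\cY$ has the equation $ww'=\varpi_K$. So $t_\ell$ is the sum of the tame characters of $w$ and $w'$, and this sum vanishes on $\Gamma_y$. In (4), when $t=t_0$, the additional monodromy around the section acts trivially on $\cF_t$.

Semistable models are compatible with base change to $\cO$. Therefore the kernels of $D_\xi\to G_K$ and $J_\xi\to G_K$ have the same images in $\GL(V)$ as the groups $G_\xi$ and $I_\xi$ of \S\ref{key-sect}. We use the latter symbols for them. By (1), $\Gamma_y$ acts on $V^{I_\xi}$ as the local monodromy of $\Psi_\xi\cF$ at $y$.

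\subsection{Proof of Theorem \ref{local} : Step 1 : The operator $N^2$}
Let $\xi_0,\dots,\xi_s$ be the components on the path from the spine to $t$. Thus $\xi_i=\xi(t,r_i)$ with $1=r_0>\dots>r_s$, and $t$ specializes to $\xi_s$.

\begin{lem}\label{square}
We have $N_{\xi_0}^2=N_{\xi_1}^2=\dots=N_{\xi_s}^2$.
\end{lem}
\begin{proof}
Let $y$ be the node between $\xi=\xi_i$ and $\xi'=\xi_{i+1}$, and put $E=N_\xi-N_{\xi'}$. The nilpotent operators $N_\xi$ and $E$ commute with each other and with $I_\xi\subset\Gamma_y$. So they preserve the isotypic components of $V$ under $I_\xi$, and they vanish on the components of multiplicity one.

By Lemma \ref{key3} (i), any other component is $L\ot(V\ot L^{-1})^{I_\xi}$ with $L$ elementary of finite order. By (3), $E$ acts on it as a multiple of the logarithm of the unipotent part of the local monodromy of $\Psi_\xi(\cF\ot L^{-1})$ at $y$. The point $y$ belongs to $\mathbb G_{m,\kappa}$ if $i=0$ and to $\A^1_\kappa$ otherwise. By Lemmas \ref{key1} and \ref{key2}, the drop at $y$ is at most $1$. Hence $E$ has rank at most $1$ on this component.

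A nilpotent operator commuting with an operator of rank one kills its image. Thus $E^2=N_\xi E=0$ on every component, and $N_{\xi'}^2=(N_\xi-E)^2=N_\xi^2$.
\end{proof}

\subsection{Proof of Theorem \ref{local} : Step 2 : From $t$ to the spine}
Let $W=N_{\xi_i}^2V$. It is independent of $i$ and is stable under every $D_{\xi_i}$. By (4) it contains $N^2\cF_t$.

Fix $\xi=\xi_i$. For $j\ge1$, the $G_\xi$-module $N_\xi^jV/N_\xi^{j+1}V$ is a quotient of $N_\xi^{j-1}V/N_\xi^jV$. So every $G_\xi$-constituent of $W$ occurs at least twice in $V$, and is an elementary character by Lemma \ref{key3} (ii). These characters have finite order. This is clear for $i>0$, and for $i=0$ it follows from (1) at the point $0$ of the line $\xi_0$. In particular, they are Kummer characters for $i=0$.

The normal subgroups $G_\xi$ and $J_\xi$ generate an open subgroup of $D_\xi^0$. Both act through finite groups on the semisimplification of the $D_\xi$-module $W$, the latter by (2). Hence $\Ev(D_\xi,W)$ is defined. The groups $D_{\xi_i}$ and $D_{\xi_{i+1}}$ both contain the decomposition group of the node between them. By \S\ref{ev-sect} and (4) we obtain
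\begin{equation}\label{transport}
\Ev(G_K,N^2\cF_t)\subset\Ev(D_{\xi_s},W)=\dots=\Ev(D_{\xi_0},W).
\end{equation}

\subsection{Proof of Theorem \ref{local} : Step 3 : Along the spine}
Let $\lambda\in\Ev(D_{\xi_0},W)$. It remains to show that $\lambda$ is cyclotomic. After enlarging $K$ and twisting $\cF$ by a Kummer sheaf, we may assume by Step 2 that $\lambda$ comes from a $D_{\xi_0}$-constituent of $V$ on which $G_{\xi_0}$ acts trivially. We choose a model as in \S\ref{model-sect} for the twisted sheaf; it again has $\xi_0$ as a component.

For a component $\xi$ on the spine, let $\Sigma(\xi)$ be the set of classes coming from the $D_\xi$-constituents of $V$ on which $G_\xi$ acts trivially. For the point $y=0$ or $\infty$ of the line $\xi$, define $\Sigma(y)$ in the same way using $D_y$ and $\Gamma_y$. Then $\Sigma(\xi)\subset\Sigma(y)$. We claim that
\begin{equation}\label{spine}
\Sigma(\xi)=\Sigma(y)\quad\text{if }\chi(\Psi_\xi\cF)=0.
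\end{equation}
Indeed, since $I_\xi\subset\Gamma_y$, both sets come from $V^{I_\xi}$. The $G_\xi$-constituents of $V^{I_\xi}$ are tame characters of $\pi_1(\mathbb G_{m,\kappa})$, and such a character is trivial as soon as it is trivial on the inertia group at $0$ or at $\infty$.

By Lemma \ref{key1}, at most one component of the spine has $\chi\ne0$. So there is none beyond $\xi_0$ in at least one of the two directions. Moving in that direction and applying \eqref{spine}, we find $\lambda\in\Sigma(y)$, where $y$ is the specialization of $0$ or $\infty$. The group $D_y$ contains a decomposition group at that point of the generic fiber. Hence $\lambda$ is cyclotomic by Lemma \ref{ends}. Together with \eqref{transport}, this proves Theorem \ref{local}. \qed

\section{Proof of the Independence Theorem}

In this section $\ell=5$. For the universal smooth hypersurface of given degree and odd dimension, the geometric monodromy group on the middle cohomology is open in the symplectic group (\cite{weil1} 5.10). By Hilbert irreducibility for $\ell$-adic Lie extensions, the Galois image of a hypersurface over $\Q$ contains this open subgroup outside a thin set of coefficients, and thin sets have density zero (\cite{serre} \S\S10.6, 13.1). We call the hypersurfaces outside this set {\it general}.

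\subsection{Proof of Theorem \ref{global} : Step 1 : The hypersurfaces}
Choose integral forms $g$ and $h$ in $x_0,\dots,x_4$, of degrees $d-2$ and $d$, such that $x_3x_4gh=0$ is a strict normal crossing divisor in $\P^4_\Q$ and the plane curve
\[
C\colon\ x_3=x_4=g=0
\]
is general. Its genus $g_C$ is at least $3$.

\begin{lem}\label{curve}
For infinitely many $p$, the geometric Frobenius at $p$ has a non-cyclotomic eigenvalue $\alpha$ on $H^1(C,\Lambda)$.
\end{lem}
\begin{proof}
The Lie algebra $\mathfrak{sp}_{2g_C}(\Q_5)$ contains $\mathfrak{gl}_3(\Q_5)$, hence an element with the eigenvalue $5^{1/3}$. For a large integer $r$, the Galois image therefore contains an element having an eigenvalue $\alpha$ with $v_5(\alpha-1)=r+1/3$. This is an open condition, so by Chebotarev's theorem it holds for infinitely many Frobenius elements. For every $j\ge1$ we then have
\[
v_5(\alpha^j-1)=r+\tfrac13+v_5(j).
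\]
The valuations of elements of $\Q_5(\mu_\infty)^\times$ lie in $\frac14\Z[\frac15]$, so $\alpha^j\notin\Q(\mu_\infty)$.
\end{proof}

Fix such a prime $p\ne5$, so large that the divisor above has strict normal crossings modulo $p$. Let $T$ be any general hypersurface whose equation is congruent to $x_3x_4g-ph$ modulo $p^2$. These form a positive proportion of all hypersurfaces of degree $d$.

\begin{lem}\label{threefold}
At $p$ we have $N^3=0$ on $M=H^3(T,\Lambda)$, and $N^2M\cong H^1(C_{\mathbb F_p},\Lambda)$ compatibly with Frobenius.
\end{lem}
\begin{proof}
Along its special fiber, the model of $T$ in $\P^4_{\Z_p}$ is \'etale locally isomorphic to an open part of $xyz=pw$. Blow up the component $x=p=0$, and then the strict transform of $y=p=0$. The first blow-up has one smooth chart and one chart with equations $p=xp'$, $yz=p'w$. The second replaces the latter by the two charts
\[
p=xp',\ w=y'z\qquad\text{and}\qquad p=xyp'',\ z=p''w.
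\]
We obtain a projective strictly semistable model with three components. Each stratum meets the locus $w\ne0$, where nothing has changed. So the triple curve is $C_{\mathbb F_p}$, and each double surface is birational to a smooth surface in $\P^3$. In particular, the double surfaces have $H^1=H^3=0$.

In the weight spectral sequence \cite{RZ}, the terms $E_1^{2,1}=H^1(C_{\mathbb F_p})$ and $E_1^{-2,5}=H^1(C_{\mathbb F_p})(-2)$ therefore survive to $E_2=E_\infty$. They are the extreme graded pieces of $M$, of weights $1$ and $5$. The operator $N$ lowers weights by $2$, and $N^2$ induces an isomorphism between these two pieces.
\end{proof}

\subsection{Proof of Theorem \ref{global} : Step 2 : Lie algebras}
Let $U$ be admissible. We may replace $k$ by a finite extension. Let $\mathbf G$ be the Zariski closure of the image of $G_k$ in $\GL(M)\times\GL(U)$, which we may assume to be connected. Suppose that it does not contain $\Sp(M)\times\{1\}$. The kernel of $\mathbf G\to\GL(U)$ is a subgroup of $\mathrm{GSp}(M)$ normalized by $\Sp(M)$, so it consists of scalars. Hence the surjection $\mathbf G\to\mathrm{PGSp}(M)$ factors through the image of $\mathbf G$ in $\GL(U)$, and even through its maximal reductive quotient.

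We may thus assume that $U$ is a direct sum of irreducible representations satisfying $(*)$. The Lie algebra of its monodromy group is a product $\mathfrak{sp}(M)\times\mathfrak g'$. One of the summands, say $U_1$, has the form $W\ot W'$, where $W$ is a non-trivial irreducible representation of $\Sp(M)$ and $W'$ is a representation of $\mathfrak g'$.

Fix a place above $p$ and a Frobenius element lifting the $f$th power of the geometric Frobenius at $p$, with $f\ge1$. It acts on $U_1$ as $\phi\ot\phi'$, where $\phi\in\Sp(M)$ agrees with its action on $M$ up to a scalar. The monodromy operator is $N_{U_1}=N\ot1+1\ot N'$, with $N$ as in Lemma \ref{threefold}. Choose an eigenvector $w'$ of $\phi'$ in $\ker N'$. Then
\[
N^2W\ot w'\subset N_{U_1}^2U_1.
\]
By $(*)$, the ratio of any two eigenvalues of $\phi$ on $N^2W$ is cyclotomic.

The semisimple part $\phi_s$ normalizes the line $\Lambda N$. By the graded Jacobson--Morozov theorem, $N$ belongs to an $\mathfrak{sl}_2$-triple whose semisimple element $H$ commutes with $\phi_s$ and satisfies $[H,N]=2N$. Choose a maximal torus of $\Sp(M)$ which contains $\phi_s$ and whose Lie algebra contains $H$. Let $\pm e_i$ be its weights on $M$. Since $N^3=0$, the subspace $N^2M$ is the eigenspace $H=2$. By Lemma \ref{threefold}, we can number the weights so that
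\[
e_1(H)=\dots=e_{2g_C}(H)=2,\qquad (e_1-e_2)(\phi_s)=(\alpha^2/p)^f,
\]
where $e_1$ and $e_2$ correspond to the eigenvalues $\alpha$ and $p/\alpha$.

The highest weight of $W$ dominates $e_1$ if the sum of its coordinates is odd, and $e_1+e_2$ if the sum is even. So $W$ has the weights $e_1$, $e_2$ in the first case, and $e_1+e_3$, $e_2+e_3$ in the second. In any representation of $\mathfrak{sl}_2$, the eigenspaces with $H\ge2$ lie in the image of $N^2$. Therefore $(\alpha^2/p)^f$ is a ratio of two eigenvalues of $\phi$ on $N^2W$. This contradicts Lemma \ref{curve}, and Theorem \ref{global} is proved. \qed

\subsection{Proof of Corollary \ref{periods}}
We call a Nori motive over $\ol\Q$ admissible if its $\ell$-adic realization is.

\begin{lem}\label{euler}
Every finitely generated subfield of $\mathbf H$ is contained in the algebraic closure of the period field of an admissible motive.
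\end{lem}
\begin{proof}
Since direct sums of admissible motives are admissible, we may treat one generator at a time. The numbers of type (3) are periods of $H^1$ of curves relative to finite sets, and these motives are admissible. They include the beta values. A power of any number of type (2) is a rational multiple of a product of beta values.

Now let $F(a;b;t)$ be of type (1). Omitting the first $j$ terms of the series leaves an algebraic multiple of ${}_{n+1}F_n(a+j,1;b+j,j+1;t)$, so we may assume that all parameters are positive. The identity
\[
b_iF(a;b;t)=\Bigl(t\frac{d}{dt}+b_i\Bigr)F(a;b_1,\dots,b_i+1,\dots,b_{n-1};t)
\]
expresses $F$ by two series for which $b_i-a_i$ is larger by one, the other differences $b_j-a_j$ are unchanged, and $\sum b_j-\sum a_j$ is not smaller. So we may also assume that $b_i>a_i$ for $i<n$. Then, up to beta values, $F$ is the Euler integral
\[
\int_{[0,1]^{n-1}}(1-tx_1\cdots x_{n-1})^{-a_n}\prod_{i<n}x_i^{a_i-1}(1-x_i)^{b_i-a_i-1}\,dx_i.
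\]
Let $m$ be a common denominator of the parameters and put $x_i=u_i^m$. The integrand becomes a regular form on the smooth variety
\[
Z\colon\quad u_i^m+v_i^m=1\ \ (i<n),\qquad w^m=1-t(u_1\cdots u_{n-1})^m\ne0.
\]
If $t\ne0,1$, the cube lifts to a chain in $Z$ with boundary in the normal crossing divisor $Z'=\{\prod u_iv_i=0\}$. So the integral is a period of $H^{n-1}(Z,Z')$. The strata on which some $u_i$ vanishes are disjoint unions of products of open Fermat curves. The substitution $x_n=(tx_1\cdots x_{n-1})^{-1}$ shows that the other strata are, up to disjoint unions, finite quotients of varieties $X(n',m,1/t)$ with $n'\le n$. By Theorem \ref{local}, duality and the localization sequences, $H^{n-1}(Z,Z')$ is admissible.

If $t=1$, first blow up the points $v_1=\dots=v_{n-1}=0$ in the product of the affine Fermat curves, and remove the strict transform of the zero locus of $1-\prod(1-v_i^m)$. This function vanishes to order $m$ along the exceptional divisors. So the cover defined by $w$ extends to an \'etale cover of what remains. The closure of the lifted open cube is a compact chain in this cover, and the form is regular along the exceptional divisors because the integral converges. The new strata are coordinate strata of the Fermat hypersurface $w^m=\sum v_i^m$. Their cohomology has constituents of dimension one over a large number field, so the same argument applies.
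\end{proof}

Let $U$ be an admissible motive. By the period conjecture, the transcendence degree of the periods of $H^3(T)$ over those of $U$ is the dimension of the kernel of
\[
G_{\mathrm{mot}}(H^3(T)\oplus U)\lra G_{\mathrm{mot}}(U).
\]
The first group contains the image of $G_k$ for a large number field $k$. So the kernel contains $\Sp(M)$ by Theorem \ref{global}. By Lemma \ref{euler}, the transcendence degree over $\mathbf H$ is therefore at least $\dim\Sp(M)=b(b+1)/2$.

In symplectic bases, the period matrix $P$ satisfies ${}^tPJP=(2\pi i)^3J$, where $J$ is the standard alternating matrix. This equation defines a geometrically irreducible variety of dimension $b(b+1)/2$ over $\mathbf H$, so $P$ is a generic point of it. For non-zero $\gamma$ and $\omega$, the function $P\mapsto{}^t\gamma P\omega$ is not constant on this variety. Its value $\int_\gamma\omega$ is thus transcendental over $\mathbf H$. \qed

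\end{document}
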